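\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{{\mathbf R}}
\newcommand\C{{\mathbf C}}
\newcommand\E{\mathcal E}
\newcommand\HH{\mathcal H}
\newcommand\MM{\mathcal M}
\newcommand\NN{\mathcal N}
\newcommand\OO{\mathcal O}
\newcommand\Sol{\mathcal S}
\newcommand\XX{\mathcal X}
\newcommand\YY{\mathcal Y}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\jy{\langle y\rangle}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

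\begin{document}

\title[Critical mass blow-up at arbitrary critical points]{Critical mass blow-up for the inhomogeneous NLS equation at arbitrary critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mass-critical focusing Schr\"odinger equation with a potential and a variable coefficient $g$ in front of the nonlinearity, in any dimension. We show that a solution carrying exactly the ground state mass attached to a point can collapse to that point if and only if the point is critical for $g$. The Hessian is arbitrary: saddles and minima are allowed. The solutions which blow up at the pseudo-conformal rate are classified. They depend on $d+2-n$ parameters, where $n$ is the Morse index of the point. At a nondegenerate critical point there are no other solutions. At degenerate points this fails: we construct solutions with the rates $t^{-(k+2)/4}$, $k\ge3$, some of which have minimal mass.
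\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem and main results}
This paper is concerned with the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u-V(x)u+g(x)|u|^{4/d}u=0,\qquad x\in\R^d,\quad d\ge1,
\end{equation}
where $g$ and $V$ are real, bounded and Lipschitz. Set $q=2+4/d$. The Cauchy problem is locally well posed in $H^1$ and in $\Sigma=\{u\in H^1,\ xu\in L^2\}$, with uniqueness in $L^\infty_tH^1$. A solution can be continued as long as it is bounded in $H^1$. Its mass $\|u\|_2^2$ and its energy
\[
E=\frac12\int|\nabla u|^2+\frac12\int V|u|^2-\frac1q\int g|u|^q
\]
are conserved (see \cite{Ca03}).

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^{q-1}=Q$, and $M=\|Q\|_2^2$. The sharp Gagliardo--Nirenberg inequality \cite{We83} gives
\begin{equation}\label{GN}
E_0(w):=\frac12\|\nabla w\|_2^2-\frac1q\|w\|_q^q\ge0\qquad\text{if }\|w\|_2^2\le M.
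\end{equation}
For $g=1$ and $V=0$, the function $t^{-d/2}e^{i|x|^2/4t-i/t}Q(x/t)$ is a solution of mass $M$ which blows up at $t=0$. F.~Merle \cite{Me93} proved that it is the only one, up to symmetries.

For variable $g$, the mass of the ground state attached to a point $x_0$ with $g(x_0)>0$ is $g(x_0)^{-d/2}M$. We ask at which points a solution with this mass can collapse, and in how many ways. After a translation, a multiplication of $u$ by a constant and a change of gauge, we may take $x_0=0$, $g(0)=1$ and $V(0)=0$. The following assumption is in force in the whole paper.

\begin{hyp}\label{hyp}
We have $g,V\in W^{1,\infty}(\R^d;\R)$, $g(0)=1$ and $V(0)=0$. Near the origin, $g$ is $C^4$ and $V$ is $C^2$. If $d\ge5$, then $|x\cdot\nabla g(x)|\le C|x|^{4/d}$.
\end{hyp}

\begin{definition}
A \emph{critical solution} is a solution $u\in C(]0,T],H^1)$ of \eqref{NLS} with mass $M$, such that $|u(t)|^2$ converges weakly to the Dirac mass $M\delta_{x=0}$ as $t\to0^+$. It is \emph{pseudo-conformal} if moreover, for some $C>0$ and all small $t$,
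\[
\|\nabla u(t)\|_2\le\frac Ct\qquad\text{and}\qquad\int_{|x|\le Ct}|u(t)|^2\ge\frac1C.
\]
\end{definition}

We write $H=\nabla^2g(0)$. The earlier results that we know concern two situations. In the first one, $g$ is flat at the origin. V.~Banica, R.~Carles and T.~Duyckaerts \cite{BCD} constructed a pseudo-conformal solution when $d\le2$, $\nabla g(0)=0$ and $H=0$. N.~Matsui \cite{Ma21} extended this to all dimensions and to rougher or unbounded potentials, still with $|g-1|\lesssim|x|^{2+r}$ for some $r>0$.

In the second one, $g$ attains its maximum at the origin, so that $M$ is the minimal mass for blow-up. F.~Merle \cite{Me96} proved nonexistence for some $g$ which are not $C^2$. For $d=2$, $V=0$, $g\in C^5$ and $H<0$, P.~Rapha\"el and J.~Szeftel \cite{RS} proved existence, and uniqueness up to phase for each admissible energy. C.~Fan and S.~Wang \cite{FW} obtained the existence part for $g\in C^2$.

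Our first result requires neither flatness nor maximality.

\begin{theorem}\label{thA}
A critical solution exists if and only if $\nabla g(0)=0$. In this case, for every $\ell>0$ and $v\in\ker H$ there is a critical solution $u\in C(]0,T],\Sigma)$ such that
\begin{equation}\label{UQ}
\|u(t)-\widetilde S(t)\|_\Sigma\underset{t\to0^+}{\longrightarrow}0,\qquad
\widetilde S(t,x)=\frac{e^{i\frac{|x|^2}{4t}+i\gamma(t)}}{\la(t)^{d/2}}\,Q\Big(\frac{x-a(t)}{\la(t)}\Big),
\end{equation}
where $\la,a,\gamma$ are continuous, $\la(t)\sim\ell t$, $a(t)=vt+o(t)$ and $\gamma(t)\sim-1/(\ell^2t)$.
\end{theorem}

The main theorem of \cite{BCD} is the existence statement for $d\le2$, $H=0$, $\ell=1$ and $v=0$.

We turn to the classification. Let $\nabla g(0)=0$ and choose coordinates such that $H=\operatorname{diag}(h_1,\dots,h_d)$. Let $F_+$ and $F_-$ be the sums of the positive and of the negative eigenspaces of $H$, and $x\mapsto x_\pm$ the projections onto them. Given $\ell>0$, define $\nu_j>0$ for $h_j>0$, and two exponents $\sigma$ and $\alpha$, by
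\[
\nu_j(\nu_j+1)=\frac{d\,h_j}{\ell^2},\qquad\sigma=\min\Big(1,\frac4d\Big),\qquad\alpha=\frac12\min\Big(\frac\sigma2,\ \min_{h_j>0}\nu_j\Big).
\]
Given also $v\in\ker H$, we associate to a solution $u$ the functions $\psi$ and $X$ defined by
\begin{equation}\label{psi}
u(t,x)=\frac{e^{i\frac{|x|^2}{4t}}}{(\ell t)^{d/2}}\,\psi\Big(t,\frac{x-vt}{\ell t}\Big),\qquad X(t)=\frac1M\int x|u(t)|^2.
\end{equation}
Let $\Sol_T(\ell,v)$ be the set of solutions $u\in C(]0,T],\Sigma)$ such that
\[
\inf_{\gamma\in\R}\|\psi(t)-e^{i\gamma}Q\|_\Sigma\le t^{\alpha/3}\ \text{ for }0<t\le T,\qquad|X_+(T)|<T^{1+\alpha}.
\]
Its elements are pseudo-conformal critical solutions.

\begin{theorem}\label{thB}
Assume that $\nabla g(0)=0$.
\begin{enumerate}
\item[(i)] If $H$ is invertible, every critical solution is pseudo-conformal.
\item[(ii)] For every pseudo-conformal solution $u$, there is a unique pair $\ell>0$, $v\in\ker H$ such that $u\in\Sol_T(\ell,v)$ for all small $T$. Moreover, $u$ has the asymptotics of Theorem~\ref{thA}.
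\item[(iii)] Let $\ell>0$, $v\in\ker H$, and let $T$ be small enough. For every $\xi\in F_+$ with $|\xi|<T^{1+\alpha}$, there is $u\in\Sol_T(\ell,v)$ such that $X_+(T)=\xi$.
\item[(iv)] If $d\le11$, the solution in \emph{(iii)} is unique up to a constant phase. The same holds for $d\ge12$ if $g$ is $C^{N+1}$ and $V$ is $C^{N-1}$ near the origin, with $N=\lfloor d/4\rfloor+1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The pseudo-conformal solutions are thus described by the phase, $\ell$, $v$ and $\xi$, that is, by $d+2-\dim F_-$ real parameters. We shall see that the momentum $\im\int\bar u\nabla u$ tends to $Mv/2$, and that
\begin{equation}\label{Etilde}
\widetilde E:=E+\frac1{2q}\int(Hy\cdot y)Q^q\quad\text{equals}\quad\frac{I_*}8,\quad\text{where}\quad I_*:=\ell^2\|yQ\|_2^2+M|v|^2.
\end{equation}
For $H<0$ only the phase and the energy remain, as in \cite{RS}. As soon as $H$ has a positive eigenvalue, the phase, the energy and the asymptotic momentum no longer determine the solution.
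\end{remark}

One may expect (i) to hold at every critical point. This is false, even for the flat coefficients of \cite{BCD}.

\begin{theorem}\label{thC}
Let $V=0$, and let $g$ be $C^\infty$ near the origin, with
\[
g(x)=1+\tfrac12Hx\cdot x+g_k(x)+O(|x|^{k+1}),
\]
where $g_k$ is a homogeneous polynomial of degree $k\ge3$. Assume either that $H=0$, or that $k=3$ and $g$ is invariant under the orthogonal symmetry with respect to $\ker H$. Let $v\in\ker H$ satisfy $g_k(v)<0$. Then there is a critical solution such that
\[
\|\nabla u(t)\|_2\underset{t\to0^+}{\sim}\frac{\|\nabla Q\|_2}{\ell\,t^{\theta}},\qquad\theta=\frac{k+2}4,\qquad\ell^4=\frac{2dM\,|g_k(v)|}{\theta(\theta-1)\|yQ\|_2^2}.
\]
\end{theorem}

\begin{remark}
Taking $g=1+\frac12Hx\cdot x-(v\cdot x)^3$ near the origin, we see that Theorem~\ref{thB}\,(i) fails for every singular matrix $H$. Taking $g\le1$ with $g=1-|x|^{2n}$ near the origin, $n\ge2$, we obtain \emph{minimal mass} solutions with the rate $t^{-(n+1)/2}$. Rates other than $1/t$ have been obtained by other mechanisms: an additional nonlinearity in \cite{LMR}, and the interaction of several bubbles in \cite{MR18}.
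\end{remark}

\begin{remark}
At degenerate points, we do not classify the critical solutions which are not pseudo-conformal. Nor have we tried to lower the regularity of the coefficients, as is done in \cite{Ma21,FW}.
\end{remark}

\subsection{Strategy of the proof}
Formally, the center $a$ and the scale $\la$ of the bubble obey
\[
\ddot a=\frac{d\,\nabla g(a)}{\la^2},\qquad\ddot\la=c_1\frac{1-g(a)}{\la^3},\qquad c_1=\frac{2dM}{\|yQ\|_2^2}.
\]
With $\la=\ell t$, the linearization of the first equation has the solutions $vt$ and $t^{1+\nu_j}$, which account for the parameters of Theorem~\ref{thB}. With $a=vt$, the second one has the solution $\ell t^\theta$ at leading order, which gives Theorem~\ref{thC}.

When $g\le1$, the conservation laws bound $E_0(u)$. This is the starting point of the classification in \cite{RS}. At other points no such bound is available, because the mass $M$ is supercritical wherever $g>1$. We recover it from a convexity property: the size of the component of the center of mass along $F_+$ is, up to a bounded term, a convex function of time. A related argument, with the weight $g-1$, excludes the noncritical points.

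Next, the pseudo-conformal identity and Banica's inequality \cite{Ba04} give the asymptotics. They also give existence, when combined with the compactness method of \cite{Me90} and a topological shooting argument as in \cite{CMM}. No estimate on the linearized flow is needed up to this point.

For uniqueness and for Theorem~\ref{thC}, we use high order profiles in the spirit of \cite{RS,LMR}, and a weighted energy estimate close to that of \cite{Ma21}. Since the nonlinearity is not $C^2$ in high dimension, we estimate the difference of two solutions in $L^2$ rather than in $H^1$.

\subsection{Structure of the paper}
Section~\ref{sec:var} collects variational estimates. The condition $\nabla g(0)=0$ is shown to be necessary in \S\ref{sec:nec}. Parts (i) and (ii) of Theorem~\ref{thB} are proved in \S\ref{sec:rig}, and part (iii) in \S\ref{sec:ex}; Theorem~\ref{thA} follows. The refined modulation is introduced in \S\ref{sec:mod}. It is applied to part (iv) in \S\ref{sec:uniq}, and to Theorem~\ref{thC} in \S\ref{sec:fast}.

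We write $f(z)=|z|^{4/d}z$, $f'$ for its real differential, $(w_1,w_2)=\re\int w_1\bar w_2$, $\Lambda=\frac d2+y\cdot\nabla$ and $\jy=(1+|y|^2)^{1/2}$. A dot denotes $d/dt$.

\section{Variational estimates}\label{sec:var}

\subsection{Classical facts}
The Pohozaev identities read $\|\nabla Q\|_2^2=\frac2q\|Q\|_q^q=dM/2$. The operator $L=-\Delta+1-f'(Q)$ acts on real and imaginary parts as
\[
L_+=-\Delta+1-(q-1)Q^{4/d},\qquad L_-=-\Delta+1-Q^{4/d}.
\]
The kernel of $L_+$ is spanned by the $\partial_jQ$, and that of $L_-$ by $Q$. Let $\rho$ be the radial solution of $L_+\rho=|y|^2Q$. Then
\begin{equation}\label{alg}
L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad(\rho,Q)=\tfrac12\|yQ\|_2^2,
\end{equation}
and there are $c,C>0$ such that for all $\eps\in H^1$,
\begin{equation}\label{coer}
(L\eps,\eps)\ge c\|\eps\|_{H^1}^2-C\big((\eps,Q)^2+|(\eps,yQ)|^2+(\eps,|y|^2Q)^2+(\eps,i\rho)^2\big).
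\end{equation}
See \cite{We85,CGNT}, and \cite[\S2]{Ma21} for this form of \eqref{coer}.

For $\phi\in C^4_c$, a solution of \eqref{NLS} satisfies $\frac d{dt}\int\phi|u|^2=2\int\nabla\phi\cdot\im(\bar u\nabla u)$ and
\begin{multline}\label{vir}
\frac{d^2}{dt^2}\int\phi|u|^2=4\int\nabla^2\phi(\nabla u,\nabla\bar u)-\int\Delta^2\phi\,|u|^2-\frac4{d+2}\int g\,\Delta\phi\,|u|^q\\
+\frac4q\int\nabla\phi\cdot\nabla g\,|u|^q-2\int\nabla\phi\cdot\nabla V|u|^2.
\end{multline}
The H\"older and Gagliardo--Nirenberg inequalities give, for any $\phi\ge0$,
\begin{equation}\label{wGN}
\int\phi^\sigma|w|^q\lesssim\|\phi w\|_2^\sigma\,\|w\|_2^{4/d-\sigma}\,\|\nabla w\|_2^2.
\end{equation}
Since $|x\cdot\nabla g|\lesssim|x|^\sigma$, a radial truncation shows that \eqref{vir} also holds for $\phi=x_j$ and $\phi=|x|^2$ when $u$ takes its values in $\Sigma$.

Finally, applying \eqref{GN} to $e^{is\phi}w$ for all $s\in\R$ gives Banica's inequality \cite{Ba04}: if $\|w\|_2^2\le M$ and $\phi$ is real,
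\begin{equation}\label{Ban}
\Big|\int\nabla\phi\cdot\im(\bar w\nabla w)\Big|\le\sqrt{2E_0(w)}\,\|w\nabla\phi\|_2.
\end{equation}

\subsection{Scale and center}
We define these parameters from the density alone.

\begin{lemma}\label{lem:dec}
There is $c_0>0$ such that every $w\in H^1$ with $\|w\|_2^2=M$ and $E_0(w)\le c_0\|w\|_q^q$ can be written
\begin{equation}\label{dec}
w(x)=\frac{e^{i\gamma}}{\la^{d/2}}(Q+\eps)\Big(\frac{x-a}\la\Big),\qquad\|\eps\|_{H^1}^2\lesssim\la^2E_0(w),\qquad\la^{-2}\approx\|w\|_q^q,
\end{equation}
where, with $\varphi(y)=(1,y)e^{-|y|^2}\in\R^{1+d}$,
\begin{equation}\label{dens}
\int\varphi\Big(\frac{x-a}\la\Big)|w|^2=\int\varphi\,Q^2.
\end{equation}
The parameters are continuous in $w$, and $(\la,a)$ depends only on $|w|$.
\end{lemma}

\begin{proof}
Optimizing sequences for the Gagliardo--Nirenberg inequality are compact up to symmetries \cite{We86}. So for small $c_0$, $w$ has the above form with $\eps$ small in $H^1$. By the implicit function theorem, we may first take $\eps$ orthogonal to $yQ$, $|y|^2Q$ and $i\rho$. Since $2(\eps,Q)=-\|\eps\|_2^2$, we have $\la^2E_0(w)=\frac12(L\eps,\eps)+o(\|\eps\|_{H^1}^2)$, and \eqref{coer} gives \eqref{dec}.

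At $w=Q$, the Jacobian of \eqref{dens} with respect to $(\la,a)$ is diagonal, and it is invertible because $Q$ is radially decreasing. Hence \eqref{dens} and $(\eps,iQ)=0$ can be achieved by changing $\log\la$, $a/\la$ and $\gamma$ by $O(\|\eps\|_2)$. This preserves \eqref{dec}. Two decompositions of $|w|$ with small remainders have close parameters, so the last assertion follows from local uniqueness in the implicit function theorem.
\end{proof}

For a solution $u$ of mass $M$, we set $\E=E_0(u)$. If $u(t)\in\Sigma$, we also set
\[
\E_1=E_0\big(e^{-i|x|^2/4t}u\big),\qquad I=\|xu\|_2^2.
\]
Both $\E$ and $\E_1$ are at least $E_0(|u|)\ge0$, and
\begin{equation}\label{EE}
\E=E-\frac12\int V|u|^2+\frac1q\int(g-1)|u|^q,\qquad\E-\E_1=\frac18\frac d{dt}\Big(\frac It\Big).
\end{equation}

\begin{lemma}\label{lem:der}
Let $u$ be a solution such that Lemma~\ref{lem:dec} applies to $|u(t)|$. Then $|\dot\la|+|\dot a|\lesssim\sqrt\E$. If $u(t)\in\Sigma$, the time derivatives of
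\[
\la/t,\qquad a/t,\qquad X/t,\qquad\big\|\max(|x|/t-R,0)\,u\big\|_2
\]
are $O(\sqrt{\E_1}/t)$, uniformly in $R\ge0$.
\end{lemma}

\begin{proof}
For the first bound, differentiate \eqref{dens} and use \eqref{Ban}. For the others, let $w=e^{-i|x|^2/4t}u$. For a weight $\phi(t,x)$,
\[
\frac d{dt}\int\phi|u|^2=\int\Big(\partial_t\phi+\frac xt\cdot\nabla\phi\Big)|u|^2+2\int\nabla\phi\cdot\im(\bar w\nabla w).
\]
For $\phi=\varphi(y)$, $y=(x-a)/\la$, the expression in the first bracket equals $-\la^{-1}\big((\dot\la-\la/t)y+\dot a-a/t\big)\cdot\nabla\varphi$. It vanishes for $\phi=x/t$ and for $\phi=\max(|x|/t-R,0)^2$. We conclude by \eqref{Ban}.
\end{proof}

If $u$ is a critical solution, then $\|\nabla u\|_2\to\infty$. By \eqref{EE}, and \eqref{wGN} with $\phi=\min(1,|x|)$, we have $\E=o(\|\nabla u\|_2^2)$. So Lemma~\ref{lem:dec} applies to $u(t)$ for small $t$, and
\begin{equation}\label{crit}
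\la\to0,\qquad a\to0,\qquad\|\eps\|_{H^1}\lesssim\la\sqrt\E\to0\qquad\text{as }t\to0.
\end{equation}

\subsection{Energy and moments}
We set $r=\la+|a|$ and $z=a/\la$. Recall that $\widetilde E$ and $I_*$ are defined in \eqref{Etilde}.

\begin{lemma}\label{lem:exp}
Assume $\nabla g(0)=0$. Let $u$ be a solution of mass $M$ such that $|u|=\la^{-d/2}|Q+\eps|((x-a)/\la)$, with $r\le1$ and $\|\eps\|_{H^1}\lesssim\delta\le1$. Then
\begin{equation}\label{star}
\la^2\E=\la^2\widetilde E+\frac{dM}8Ha\cdot a+O\big(r^2(|a|+\delta+r^2)+\delta^q\big).
\end{equation}
If moreover $|a|+\delta\lesssim\la\lesssim t\le1$ and $I\lesssim t^2$, then
\begin{gather}
\E=\widetilde E+\frac{dM}8Hz\cdot z+O(t^\sigma),\qquad t\frac d{dt}(\E-\E_1)=2\E_1+O(t^\sigma),\label{pc}\\
X=a+O(t\la),\qquad\ddot X=d\,\la^{-2}Ha+O(1).\label{Xeq}
\end{gather}
The constants depend only on $g$, $V$ and the constants in the hypotheses.
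\end{lemma}

\begin{proof}
For $n\in\{2,q\}$ we have
\begin{equation}\label{point}
\big||Q+\eps|^n-Q^n\big|\lesssim Q^{n-1}|\eps|+|\eps|^n.
\end{equation}
Hence, if $|\Phi(x)|\lesssim\min(1,|x|^j)$,
\begin{equation}\label{Phi}
\begin{aligned}
\la^2\int\Phi|u|^q&=\int\Phi(a+\la y)Q^q+O(r^j\delta+\delta^q),\\
\int\Phi|u|^2&=\int\Phi(a+\la y)Q^2+O(r^j\delta+\delta^2).
\end{aligned}
\end{equation}
We apply this to $g-1$ and $V$ in \eqref{EE}, and expand $g$ to order three and $V$ to order one. Since $Q$ is even, the cubic term of $g$ contributes $O(|a|r^2)$, and the linear term of $V$ contributes $O(\la^2|a|)$. This gives \eqref{star}, and the first part of \eqref{pc}.

Under the additional hypotheses, $\la\|y\eps\|_2\lesssim t$. By \eqref{vir},
\[
\ddot I=16\E+\frac8q\int\big(x\cdot\nabla g-2(g-1)\big)|u|^q-4\int x\cdot\nabla V|u|^2.
\]
The last term is $O(t)$. The weight in the middle term is $O(\min(|x|^3,|x|^\sigma))$, so by \eqref{wGN} this term is $O(\la+t^\sigma\delta^2/\la^2)$. Thus $\ddot I=16\E+O(t^\sigma)$. Since $t\frac{d^2}{dt^2}(I/t)=\ddot I-2\frac d{dt}(I/t)$, the second part of \eqref{pc} follows from \eqref{EE}.

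Finally $M(X-a)=\la\int y(|Q+\eps|^2-Q^2)=O(t\delta)$, and the formula for $\ddot X$ follows from \eqref{vir} and \eqref{Phi} with $\Phi=\nabla g$.
\end{proof}

\begin{lemma}\label{lem:conv}
Let $\ell>0$, $v\in\ker H$, and suppose that at a small time $t$,
\begin{equation}\label{rates}
|\la/t-\ell|+|a/t-v|+\sqrt{\E_1}+|I/t^2-I_*|\lesssim t^\alpha.
\end{equation}
Let $\gamma$ be given by Lemma~\ref{lem:dec} for $w=e^{-i|x|^2/4t}u$. Then
\[
\|\psi-e^{i\gamma}Q\|_\Sigma+\|u-\widetilde S\|_\Sigma\lesssim t^{\alpha/2}.
\]
\end{lemma}

\begin{proof}
The remainder of $w$ satisfies $\|\eps\|_{H^1}\lesssim t^{1+\alpha}$, so $\|\psi-e^{i\gamma}Q\|_{H^1}\lesssim t^\alpha$. Next,
\[
\|(v+\ell y)(\psi-e^{i\gamma}Q)\|_2^2=I/t^2-I_*-2\big(|v+\ell y|^2e^{i\gamma}Q,\psi-e^{i\gamma}Q\big)\lesssim t^\alpha.
\]
Hence $\|y\eps\|_2\lesssim t^{\alpha/2}$. To conclude, note that $\|u-\widetilde S\|_\Sigma\lesssim t^{-1}\|\eps\|_{H^1}+\|y\eps\|_2$.
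\end{proof}

\section{The necessary condition}\label{sec:nec}

\begin{proposition}\label{prop:nec}
If $\nabla g(0)\ne0$, there is no critical solution.
\end{proposition}

\begin{proof}
Let $u$ be a critical solution, and $\delta=\la\sqrt\E$. By Lemma~\ref{lem:der} and \eqref{crit}, $|\la\dot\la|\lesssim\delta\lesssim1$, so $\la^2\lesssim t$. Let $\chi\in C_c^\infty$ be equal to $1$ near the origin. For a small $R>0$ to be fixed, set
\[
\phi(x)=\chi(x/R)(g(x)-1),\qquad J(t)=\int\phi|u(t)|^2.
\]
We multiply \eqref{vir} by $\la^2$ and let $t\to0$, using \eqref{crit}. The first and third terms cancel in the limit by the Pohozaev identities, and we get $\la^2\ddot J\to dM|\nabla g(0)|^2$. Therefore $\ddot J\gtrsim1/t$, and $\dot J\to-\infty$. Since $J(0^+)=0$,
\begin{equation}\label{Jinf}
J(t)/t\to-\infty\qquad\text{as }t\to0.
\end{equation}

We now bound $J$ from below. As $Q$ is even, $\int(g(a+\la y)-g(a))Q^q=O(\la^2)$. So \eqref{EE} and \eqref{point} yield
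\[
\delta^2=\frac{g(a)-1}q\|Q+\eps\|_q^q+O(\la^2+\la\delta+\delta^q).
\]
Thus $g(a)-1\ge c\delta^2-C\la^2$ for small $t$, with $c>0$ independent of $R$. In the same way, since $\|\phi\|_\infty\le CR$,
\[
J\ge M(g(a)-1)-C_R(\la^2+\la\delta)-CR\delta^2.
\]
Fixing $R$ small, we obtain $J\ge-C\la^2\ge-Ct$. This contradicts \eqref{Jinf}.
\end{proof}

\section{Rigidity}\label{sec:rig}

From now on, $\nabla g(0)=0$. The main result of this section is:

\begin{proposition}\label{prop:rig}
Let $u$ be a critical solution. Assume that $H$ is invertible, or that $u$ is pseudo-conformal. Then $u$ takes its values in $\Sigma$, $\E-\E_1\to\widetilde E$ as $t\to0$, and there are $\ell>0$ and $v\in\ker H$ such that $8\widetilde E=I_*$ and the left hand side of \eqref{rates} is $O(t^{3\alpha/2})$.
\end{proposition}

\begin{proof}
Here $t$ is small and the constants may depend on $u$. Let $\delta=\la\sqrt\E$. By \eqref{star} and \eqref{crit}, $\delta\lesssim r$. We also have
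\begin{equation}\label{cone}
r\lesssim\la+|a_+|.
\end{equation}
If $H$ is invertible, this follows from \eqref{star} and $\E\ge0$. If $u$ is pseudo-conformal, the definition and \eqref{crit} give $\la\approx t$ and $|a|\lesssim t$.

\smallbreak
\noindent\emph{Step 1: convexity.} Let $\chi$ be as in \S\ref{sec:nec}, and $X^\chi=M^{-1}\int x\chi|u|^2$. By \eqref{Phi}, $X^\chi=a+O(r^2)$. We apply \eqref{vir} with $\phi=x_j\chi$. The first three terms are supported away from the origin, so they are $O(1+\delta^2/\la^2)$. Using \eqref{Phi} for the fourth, we get
\[
\ddot X^\chi=\la^{-2}\big(d\,HX^\chi+O(r^2)\big).
\]
Let $Y=\sum_{h_j>0}|X_j^\chi|$, and let $h$ be the smallest positive eigenvalue of $H$. (If there is none, then $Y=0$ and the claims on $Y$ below are trivial.) By \eqref{cone}, $r\lesssim\la+Y$. Hence, in the sense of distributions,
\begin{equation}\label{Y}
\ddot Y\ge\big(d\,h-o(1)\big)\frac Y{\la^2}-C.
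\end{equation}
The function $Y+Ct^2/2$ is convex, nonnegative, and tends to $0$ as $t\to0$. Its derivative is therefore nonnegative and nondecreasing. It follows that
\begin{equation}\label{Yint}
|\dot Y|\lesssim1,\qquad Y\lesssim t,\qquad\int_0\frac Y{\la^2}\,dt<\infty.
\end{equation}
By Lemma~\ref{lem:der}, $|\la\dot\la|\lesssim\la+Y\lesssim\la+t$. Integrating, we get $\sup_{]0,t]}\la^2\lesssim t\sup_{]0,t]}\la+t^2$, so $\la\lesssim t$.

Let $\zeta=Y/\la$. Then $|\la\dot\zeta|\lesssim1+\zeta^2$. In the time variable $\int dt/\la$, which runs over a half-line, $\arctan\zeta$ is Lipschitz, and it is integrable by \eqref{Yint}. Hence $\zeta\to0$, and $|a|+\delta\lesssim\la$. In particular $\E$ is bounded. Since $|z_+|\lesssim\zeta+\la$ and $\la\lesssim t$, we also have
\begin{equation}\label{zplus}
z_+\to0,\qquad\int_0|z_+|\frac{dt}t<\infty.
\end{equation}
By \eqref{Ban}, $\|\min(|x|,R)u\|_2$ is Lipschitz in $t$, uniformly in $R$, and it vanishes at $t=0$. Thus $u(t)\in\Sigma$ and $I\lesssim t^2$, so that \eqref{pc} and \eqref{Xeq} hold.

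\smallbreak
\noindent\emph{Step 2: the limit of $\E-\E_1$.} By \eqref{Ban}, $|\dot I|\lesssim t$, so $\E-\E_1$ is bounded. As $\E_1\ge0$, \eqref{pc} shows that $\int_0\E_1\,dt/t<\infty$ and that $\E-\E_1$ has a limit at $0$. This limit is also that of $t^{-1}\int_0^t\E$.

Let $D=\dot X-X/t$. By Lemma~\ref{lem:der}, $|D|^2\lesssim\E_1$, and by \eqref{Xeq},
\[
\frac d{dt}(X\cdot D)=|D|^2+X\cdot\ddot X=|D|^2+d\,Hz\cdot z+O(t).
\]
Choose $t_n\to0$ with $\E_1(t_n)\to0$, and integrate over $]0,t_n]$. Since $|X|\lesssim t$, we get $t_n^{-1}\int_0^{t_n}Hz\cdot z\to0$. By \eqref{pc}, the limit above is $\widetilde E$. Therefore $I/t^2\to8\widetilde E$ and, integrating \eqref{pc},
\begin{equation}\label{key}
\E_1(t)+2\int_0^t\E_1\frac{dt'}{t'}=\frac{dM}8Hz\cdot z+O(t^\sigma).
\end{equation}
In particular,
\begin{equation}\label{key2}
\sqrt{\E_1}+|z_-|\lesssim|z_+|+t^{\sigma/2}.
\end{equation}

\smallbreak
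\noindent\emph{Step 3: the parameters $\ell$ and $v$.} By \eqref{zplus} and \eqref{key2}, $Hz\to0$ and $\int_0\sqrt{\E_1}\,dt/t<\infty$. By Lemma~\ref{lem:der}, $\la/t\to\ell\ge0$ and $a/t\to v$, and $Hv=0$.

The measures $t^d|u(t,tx)|^2dx$ converge weakly to the image of $Q^2dy$ under $y\mapsto v+\ell y$. Their second moments are tight. Indeed, by Lemma~\ref{lem:der}, for $t\le t_1$,
\[
\|\max(|x|/t-R,0)u(t)\|_2\le\|\max(|x|/t_1-R,0)u(t_1)\|_2+C\int_0^{t_1}\sqrt{\E_1}\,\frac{dt'}{t'},
\]
and we may take $t_1$ small, then $R$ large. Hence $8\widetilde E=\lim I/t^2=I_*$.

Let us show that $\ell>0$. This is clear if $u$ is pseudo-conformal. Suppose that $H$ is invertible and $\ell=0$. Then $v=0$ and $\widetilde E=0$. Now \eqref{star} gives $\delta^2+|a|^2\lesssim|a_+|^2+\la^4$, so $\delta\lesssim Y+\la^2$. By Lemma~\ref{lem:der}, $|\dot\la/\la|\lesssim Y/\la^2+1$, which is integrable by \eqref{Yint}. This contradicts $\la\to0$.

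\smallbreak
\noindent\emph{Step 4: rates.} Let $\alpha'=3\alpha/2$. Since $\la\sim\ell t$, \eqref{Y} gives $\ddot Y\ge cY/t^2-C$ near $0$, for some $c>\alpha'(\alpha'+1)$. For large $K$, the function $Kt^{1+\alpha'}$ satisfies the opposite inequality. Both functions vanish at $t=0$, so the maximum principle gives $Y\lesssim t^{1+\alpha'}$. Then $\sqrt{\E_1}\lesssim t^{\alpha'}$ by \eqref{key2}. The remaining bounds follow by integrating those of Lemma~\ref{lem:der}, with $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}\,(i) and (ii)]
By Proposition~\ref{prop:rig}, Lemma~\ref{lem:conv} and \eqref{Xeq}, $u$ belongs to $\Sol_T(\ell,v)$ for small $T$, and \eqref{UQ} holds. The pair $(\ell,v)$ is determined by the limit of $t^d|u(t,tx)|^2$. Note also that $\dot X=X/t+D\to v$, which gives the asymptotic momentum.

It remains to study $\gamma$. In the time variable $\tau=-1/(\ell^2t)$, the function $\psi$ solves
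\begin{equation}\label{psieq}
i\partial_\tau\psi+\Delta\psi+Gf(\psi)-W\psi=0,\quad G=g(tv+t\ell y),\quad W=\ell^2t^2V(tv+t\ell y).
\end{equation}
Hence $\int\psi Q=e^{i\gamma}(M+o(1))$ and $\frac d{d\tau}\int\psi Q=ie^{i\gamma}(M+o(1))$. The argument of $\int\psi Q$ is thus equivalent to $\tau$, and so is $\gamma$.
\end{proof}

\section{Existence}\label{sec:ex}

In this section we prove Theorem~\ref{thB}\,(iii). Together with part (ii) and Proposition~\ref{prop:nec}, it implies Theorem~\ref{thA}.

Let $\nu$ be the diagonal matrix with entries $\nu_j$, acting on $F_+$. For $0<t_0<T$ and $\xi_0\in F_+$ with $|\xi_0|\le t_0^\alpha$, let $u$ be the solution with data
\[
u(t_0,x)=(\ell t_0)^{-d/2}\exp\Big(i\frac{|x|^2}{4t_0}+\frac i2\nu\xi_0\cdot x\Big)\,Q\Big(\frac{x-(v+\xi_0)t_0}{\ell t_0}\Big).
\]
Set $Z=X/t-v$ and $\partial=t\,d/dt$. At $t=t_0$,
\[
\la=\ell t_0,\quad Z=\xi_0,\quad\partial Z=\nu\xi_0,\quad\E_1=O(t_0^{2\alpha}),\quad I/t_0^2=I_*+O(t_0^\alpha).
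\]

\subsection{Uniform estimates}
Assume that on some interval $[t_0,t_1]\subset[t_0,T]$,
\begin{equation}\label{boot}
|Z_+|\le t^\alpha,\qquad|Z|\le2t^\alpha,\qquad\ell/2\le\la/t\le2\ell,\qquad\E_1\le1,\qquad I\le2I_*t^2.
\end{equation}
The constants below do not depend on $t_0$, $\xi_0$, $t_1$ or $T$. For small $T$, Lemma~\ref{lem:dec} applies to $e^{-i|x|^2/4t}u$, and Lemma~\ref{lem:exp} applies with $\delta=\la$. Since $a/t=v+Z+O(t)$ and $Hv=0$, we have $Hz\cdot z=O(t^{2\alpha})$. So \eqref{pc} gives
\[
\E_1(t)+2\int_{t_0}^t\E_1\frac{dt'}{t'}=\E_1(t_0)+\E(t)-\E(t_0)+O(t^\sigma)=O(t^{2\alpha}).
\]
By Lemma~\ref{lem:der}, \eqref{rates} holds on $[t_0,t_1]$. Then \eqref{Xeq} becomes
\[
\partial^2Z+\partial Z=t\ddot X=d\,\ell^{-2}HZ+O(t^{2\alpha}).
\]
If $h_j\le0$, the solutions of the homogeneous equation for $Z_j$ are bounded as $\log t$ increases, and the data vanish. Hence $Z_j=O(t^{2\alpha})$. If $h_j>0$, the equation reads $(\partial+\nu_j+1)(\partial-\nu_j)Z_j=O(t^{2\alpha})$, and our choice of data gives
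\begin{equation}\label{out}
\partial Z_+=\nu Z_++O(t^{2\alpha}).
\end{equation}
For small $T$, all the inequalities in \eqref{boot} except the first are strictly improved. So $u$ exists and satisfies \eqref{rates} as long as $t\le T$ and $|Z_+|\le t^\alpha$.

\subsection{Shooting and compactness}
Let $t_*(\xi_0)$ be the first time when $|Z_+|=t^\alpha$, or $T$ if there is none. By \eqref{out}, when $|Z_+|=t^\alpha$,
\[
\partial\big(t^{-2\alpha}|Z_+|^2\big)\ge2(\min_j\nu_j-\alpha)-Ct^\alpha>0.
\]
Hence $t_*$ is continuous. The map $t_0^{-\alpha}\xi_0\mapsto t_*^{-\alpha}Z_+(t_*)$ is then a continuous map of the closed unit ball of $F_+$ into itself, equal to the identity on the sphere. By Brouwer's theorem, it is onto. Choose $\xi_0$ whose image is $T^{-1-\alpha}\xi$. As this point is interior, $t_*=T$ and $X_+(T)=\xi$. (If $F_+=\{0\}$, we simply take $\xi_0=0$.)

By Lemma~\ref{lem:conv}, the corresponding solution satisfies $\inf_\gamma\|\psi-e^{i\gamma}Q\|_\Sigma\le t^{\alpha/3}$ on $[t_0,T]$ if $T$ is small. Now let $t_0\to0$. On compact subsets of $]0,T]$, these solutions are bounded in $\Sigma$, and their time derivatives in $H^{-1}$. The embedding $\Sigma\subset L^2\cap L^q$ is compact, so a subsequence converges in $L^2\cap L^q$, locally uniformly in time. The limit is a solution in $L^\infty_{\rm loc}(]0,T],\Sigma)$, hence in $C(]0,T],\Sigma)$ by uniqueness. The bound on $\psi$ and the value of $X_+(T)$ pass to the limit. \qed

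\section{Introducing a refined modulation}\label{sec:mod}

\subsection{The profile}
Let $p=(\la,a,b,\beta)\in\R\times\R^d\times\R\times\R^d$, and write
\begin{equation}\label{mod}
u(t,x)=\la^{-d/2}e^{i(\gamma+\beta\cdot y+b|y|^2/4)}w(s,y),\qquad y=\frac{x-a}\la,\qquad\frac{ds}{dt}=\frac1{\la^2}.
\end{equation}
In this section, $g$ and $V$ are evaluated at $a+\la y$. Given functions $A(p)\in\R^d$ and $B(p)\in\R$, set $\Omega=A\cdot y+B|y|^2/4$. A direct computation turns \eqref{NLS} into
\begin{equation}\label{weq}
iw_s+\Delta w-w+gf(w)-\la^2Vw-\Omega w=\MM w,
\end{equation}
where $\MM=im_1\Lambda+im_2\cdot\nabla+m_3+m_4\cdot y+m_5|y|^2$ and
\begin{gather*}
m_1=\la_s/\la-b,\qquad m_2=a_s/\la-2\beta,\qquad m_3=\gamma_s-1-|\beta|^2-m_2\cdot\beta,\\
m_4=\beta_s-b\beta-A-m_1\beta-bm_2/2,\qquad4m_5=b_s-b^2-B-2bm_1.
\end{gather*}
We write $m=(m_1,\dots,m_5)$. The vector $p_s-\XX p$ is linear in $m$, where
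\[
\XX=b\la\,\partial_\la+2\la\beta\cdot\nabla_a+(b^2+B)\partial_b+(b\beta+A)\cdot\nabla_\beta.
\]
In terms of the velocities $\la_1=b/\la$ and $a_1=2\beta/\la$,
\begin{equation}\label{ode}
\begin{aligned}
\dot\la&=\la_1+m_1/\la,&\qquad\dot\la_1&=\la^{-3}(B+4m_5+bm_1),\\
\dot a&=a_1+m_2/\la,&\dot a_1&=\la^{-3}(2A+2m_4+bm_2).
\end{aligned}
\end{equation}

Let $g_n$ denote the term of degree $n$ in the Taylor expansion of $g$ at $0$. Below, $K$ is an exponent which may change from line to line.

\begin{lemma}\label{lem:prof}
Let $2\le j\le N$. Assume that near the origin, $g$ is $C^{N+1}$, $V$ is $C^{N-1}$ and $g-1=O(|x|^j)$. If $j>2$, assume $V=0$. There are polynomials $A(p),B(p)=O(|p|^j)$ and, for small $p$, a smooth function $P(p,y)$ such that $\|P\|_2^2=M$, $|P-Q|\le Q/2$,
\[
|\nabla_p^{n}\nabla_y^{n'}(P-Q)|\lesssim|p|^{j-n}\jy^KQ\qquad(n\le2,\ n'\le3),
\]
and $\Psi=i\XX P+\Delta P-P+gf(P)-\la^2VP-\Omega P$ satisfies
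\[
|\Psi|+|\nabla_y\Psi|+|p||\nabla_p\Psi|\lesssim|p|^{N+1}\jy^KQ.
\]
For $n=j$, and also for $n=j+1\le N$ if $V=0$, the terms of degree $n$ of $A$ and $B$ do not depend on $N$ and satisfy
\begin{equation}\label{AB}
A_n=O(\la r^{n-1}),\qquad B_n=-c_1g_n(a)+O(\la^2r^{n-2}).
\end{equation}
Moreover $A_2=\frac d2\la Ha$ and $B_2=-\frac{c_1}2Ha\cdot a$.
\end{lemma}

\begin{proof}
Let $\YY$ be the set of smooth functions each of whose derivatives is $O(\jy^KQ)$ for some $K$. Recall that $Q\in\YY$ and $Q\approx\jy^{-(d-1)/2}e^{-|y|}$. Comparison with $|y|^Ke^{-|y|}$ for large $|y|$ shows that $L_\pm^{-1}$ maps $\YY\cap(\ker L_\pm)^\perp$ into $\YY$.

We first solve $\Psi=0$ and $\|P\|_2^2=M$ up to degree $N$, in the sense of formal series in $p$. Write $P=Q+\sum_{n=j}^NP_n=Q(1+\pi)$, where $P_n$ is homogeneous of degree $n$ with coefficients in $\YY$. We expand $g$, $V$ and $f(P)=Q^{q-1}f(1+\pi)$ by Taylor's formula. Since $\XX$ raises the degree, the equation at degree $n$ is
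\[
LP_n=\Phi_n-(A_n\cdot y+B_n|y|^2/4)Q,
\]
where $\Phi_n$ has coefficients in $\YY$ and is the term of degree $n$ in the error of the previous approximation. For that approximation, $\im\int\Psi\bar P=\frac12\XX\|P\|_2^2$, and $\|P\|_2^2-M$ starts at degree $n$. Taking the terms of degree $n$, we get $(\im\Phi_n,Q)=0$. So the imaginary part can be solved, with $\im P_n\perp Q$.

For the real part, we choose $A_n$ so that the right hand side is orthogonal to $\nabla Q$, and we take $\re P_n\perp\nabla Q$. Changing $B_n$ adds a multiple of $\rho$ to $P_n$. Since $(\rho,Q)\ne0$, there is a unique $B_n$ for which the mass has no term of degree $n$.

Let $\Theta\in C_c^\infty(\C;\C)$ be the identity near $0$, with $|\Theta|\le1/4$. We define $P$ as $Q(1+\Theta(\pi))$, multiplied by the positive constant which makes its mass $M$. The truncation acts only where $|p|\jy^K\gtrsim1$, and the constant is a smooth function of $p$ equal to $1+O(|p|^{N+1})$. The function $\pi\mapsto f(1+\Theta(\pi))$ has bounded derivatives of all orders. Since $g$ and $V$ are Lipschitz, the Taylor remainder estimates for them and their gradients hold on all of $\R^d$. The stated bounds follow.

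Finally $P_j$ is real, so $i\XX P_j$ is purely imaginary. For the values of $n$ in the statement, we thus have $\re\Phi_n=g_n(a+\la y)Q^{q-1}$ and $(P_n,Q)=0$. Pairing the equation with $\nabla Q$ and $\Lambda Q$ gives
\[
A_n=\frac{2\la}{qM}\int(\nabla g_n)(a+\la y)Q^q,\qquad B_n=-\frac4{\|yQ\|_2^2}\int g_n(a+\la y)Q^{q-1}\Lambda Q.
\]
We conclude using $\int Q^{q-1}\Lambda Q=dM/2$ and $\int(Hy\cdot y)Q^{q-1}\Lambda Q=0$. The latter cancellation was observed in \cite{RS}.
\end{proof}

Since $|P|\approx Q$, we have $|f'(P+\eps)-f'(P)|\lesssim Q^{4/d-1}|\eps|$ if $d\ge4$. If $d\le3$, a term $|\eps|^{4/d}$ must be added. By Sobolev embedding, for $\|\eps\|_{H^1}\le1$,
\begin{equation}\label{nl}
\big\|\jy^KQ\,|f'(P+\eps)-f'(P)|\big\|_2\lesssim\|\eps\|_{H^1}.
\end{equation}
The same holds with $|\cdot|^{4/d}$ in place of $f'$.

\subsection{Energy estimates}
Let $u$ be a solution of mass $M$ with values in $\Sigma$. In \eqref{mod}, we write $w=P(p)+\eps$ and require
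\begin{equation}\label{orth}
(\eps,\chi)=0\qquad\text{for all }\chi\in\OO=\{y_lQ,\ |y|^2Q,\ i\partial_lQ,\ i\Lambda Q,\ i\rho\ ;\ 1\le l\le d\}.
\end{equation}
The linear map $m\mapsto(\MM Q,i\chi)_{\chi\in\OO}$ is invertible by \eqref{alg}. So if $|p|+\|\eps\|_{H^1}$ is small and $\|y\eps\|_2\lesssim1$, the implicit function theorem yields \eqref{orth} after a locally unique change of $\log\la$, $a/\la$, $b$, $\beta$, $\gamma$ by $O(\|\eps\|_2)$. This multiplies $\|\eps\|_{H^1}$ and $\|\jy\eps\|_2$ at most by a constant. The resulting parameters are $C^1$ in time.

Introduce
\begin{gather*}
\HH=\frac12\|\eps\|_{H^1}^2+\frac{\la^2}2\int V|\eps|^2-\int g\mathcal F,\qquad\mathcal F=\frac{|P+\eps|^q-|P|^q}q-\re\big(f(P)\bar\eps\big),\\
\HH'=-\Delta\eps+\eps+\la^2V\eps-g\big(f(P+\eps)-f(P)\big).
\end{gather*}
Then \eqref{weq} becomes
\begin{equation}\label{epseq}
i\eps_s=\HH'+(\Omega+\MM)\eps+R,\qquad R=\MM P-i(p_s-\XX p)\cdot\nabla_pP-\Psi.
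\end{equation}

\begin{lemma}\label{lem:en}
Let $k$ be an integer with $2\le k\le N$ and $k<2j$. Let $\omega=t^{k/2}$ and $0<\kappa\le\min(\sigma,1/2)$. Assume that on an interval of small times,
\begin{equation}\label{regime}
\la^2\approx t\omega,\quad|a|\lesssim t,\quad|b|\lesssim\omega,\quad|\beta|\lesssim\la,\quad\|\eps\|_{H^1}\lesssim t^\kappa\omega,\quad\|y\eps\|_2\lesssim1.
\end{equation}
Then $\HH\approx\|\eps\|_{H^1}^2$, and $\NN=\HH^{1/2}$, $\NN_1=\|\jy\eps\|_2$ satisfy
\begin{align}
|m|&\le C\big(t^\kappa\omega\NN+t^{N+1}\big),\label{mest}\\
|t\dot\NN|&\le C_0\,\omega^{-1}(|A|+|B|)\NN_1+Ct^\kappa(\NN+\omega\NN_1)+C\omega^{-1}t^{N+1},\label{N0}\\
\omega|t\dot\NN_1|&\le C_0\,\NN+Ct^{N+1}.\label{N1}
\end{align}
The constant $C_0$ does not depend on $N$, although $C$ and the required smallness of $t$ may.
\end{lemma}

\begin{proof}
We have $|p|\lesssim t$ and $t^j\le t^\kappa\omega$. Conservation of mass gives
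\begin{equation}\label{mass}
(\eps,Q)=(\eps,Q-P)-\tfrac12\|\eps\|_2^2.
\end{equation}
Since $\HH=\frac12(L\eps,\eps)+o(\|\eps\|_{H^1}^2)$, the first claim follows from \eqref{coer}, with constants independent of $N$.

By \eqref{alg} and \eqref{orth}, $(L\eps,i\chi)=c_\chi(\eps,Q)$ for $\chi\in\OO$, with constants $c_\chi$. Pairing \eqref{epseq} with $i\chi$, we obtain
\begin{equation}\label{sys}
(R+\Psi+\MM\eps,i\chi)=(\Psi-\HH'+L\eps-\Omega\eps,i\chi)-c_\chi\Big((\eps,Q-P)-\tfrac12\|\eps\|_2^2\Big).
\end{equation}
The left hand side is linear in $m$, and is a small perturbation of $(\MM Q,i\chi)$. By \eqref{nl}, the right hand side is $O(t^{N+1}+t^j\NN+\NN^2)$. This proves \eqref{mest}. In particular,
\[
|m|\lesssim t^\kappa\omega^2,\quad|p_s|\lesssim t^\kappa\omega,\quad|\la_s|\lesssim\la\omega,\quad|a_s|\lesssim t\omega,\quad\|R\|_\Sigma\lesssim t^\kappa\omega\NN+t^{N+1}.
\]
By Assumption~\ref{hyp} and \eqref{wGN}, we also have
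\begin{equation}\label{far}
|\la y\cdot(\nabla g)(a+\la y)|\lesssim t^\sigma\jy^\sigma,\qquad\int\jy^\sigma|\mathcal F|\lesssim\NN^2.
\end{equation}

We now differentiate $\HH$. It is a combination of the mass, the energy, $I$, $\dot I$, $X$, $\dot X$, and of terms which are affine in $u$. The computation is therefore justified for solutions in $\Sigma$, by the conservation laws and \eqref{vir}. With $\widetilde\Omega=\Omega+m_3+m_4\cdot y+m_5|y|^2$, it gives
\[
\frac{d\HH}{ds}=-(\HH',i\widetilde\Omega\eps)+(\HH',m_1\Lambda\eps+m_2\cdot\nabla\eps)-(\HH',iR)+p_s\cdot\nabla_p\HH.
\]

In the first term, the Laplacian contributes at most $\int|\nabla\widetilde\Omega||\eps||\nabla\eps|$, which is bounded by $C_0(|A|+|B|+|m|)\NN\NN_1$. For the nonlinear part we use
\begin{equation}\label{gauge}
\im\big((f(P+\eps)-f(P))\bar\eps\big)=\big(|P+\eps|^{4/d}-|P|^{4/d}\big)\im(P\bar\eps).
\end{equation}
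By \eqref{nl}, its contribution is $O((t^j+|m|)\NN^2)$.

In the second term, we integrate by parts using
\[
\re\big((f(P+\eps)-f(P))\nabla\bar\eps\big)=\nabla\mathcal F-\re\big((f(P+\eps)-f(P)-f'(P)\eps)\nabla\bar P\big).
\]
By \eqref{nl} and \eqref{far}, this term is $O(|m|\NN(\NN+\NN_1))$. The third term is $O(\NN\|R\|_{H^1})$.

In the last term, the variation of $P$ contributes $O(|p_s|\NN^2)$ by \eqref{nl}. That of $g$ contributes $O(t^\sigma\omega\NN^2)$ by \eqref{far}, and that of $\la^2V$ contributes $O(\la^2\omega\NN\NN_1)$. Since $t\frac d{dt}=\frac t{\la^2}\frac d{ds}$ and $t/\la^2\approx\omega^{-1}$, we obtain \eqref{N0}.

Finally, pair \eqref{epseq} with $i\jy^2\eps$, and use \eqref{gauge} and \eqref{nl}. This gives $|\frac d{ds}\NN_1|\le C_0\NN+C(|m|\NN_1+\|R\|_\Sigma)$, hence \eqref{N1}.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

In this section we prove Theorem~\ref{thB}\,(iv). We take $j=k=2$ and $N=\max(3,\lfloor d/4\rfloor+1)$, and we fix $0<\kappa\le\alpha/3$ with $N\sigma\ge1+\kappa$. The pair $(\ell,v)$ is fixed and $T$ is small. The constants depend neither on $T$ nor on the solutions.

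\subsection{Refined a priori estimates}
With the notation of \eqref{ode}, we now set
\[
Z=(Z^1,Z^2,Z^3,Z^4)=(\la/t,\ a/t,\ \la_1,\ a_1),
\]
so that $p=t\,(Z^1,Z^2,Z^1Z^3,Z^1Z^4/2)$.

\begin{lemma}\label{lem:up}
Every $u\in\Sol_T(\ell,v)$ has on $]0,T]$ a decomposition \eqref{mod}, \eqref{orth} such that
\[
Z=(\ell,v,\ell,v)+O(t^\kappa),\qquad\|\eps\|_{H^1}+t\|y\eps\|_2\lesssim t^N,\qquad|m|\lesssim t^{N+1}.
\]
\end{lemma}

\begin{proof}
By the definition of $\Sol_T$, Lemma~\ref{lem:dec} applies to $e^{-i|x|^2/4t}u$, with $|\la/t-\ell|+|a/t-v|+\|\eps\|_\Sigma\lesssim t^\kappa$. Moreover $I\lesssim t^2$. By Proposition~\ref{prop:rig}, $\E-\E_1\to\widetilde E=I_*/8$. Applying \eqref{star} with the small quantity $\delta=\la E_0(|u|)^{1/2}\le\la\sqrt\E$, we get $\delta\lesssim t$. So \eqref{pc}, and hence \eqref{key}, hold on $]0,T]$ with uniform constants. Since $Hv=0$, we deduce $\E_1\lesssim t^{2\kappa}$ and $\|\eps\|_{H^1}\lesssim t^{1+\kappa}$.

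This is a decomposition of the form \eqref{mod}, with $b=\la^2/t$ and $\beta=\la a/2t$. We replace $Q$ by $P$, at a cost $O(t^2)$, and impose \eqref{orth}. We obtain the estimate on $Z$, and $\NN+t\NN_1\lesssim t^{1+\kappa}$. Thus \eqref{regime} holds, with $\omega=t$.

Since $Ha=O(t^{1+\kappa})$, Lemma~\ref{lem:prof} gives $|A|+|B|\lesssim t^{2+\kappa}$. By Lemma~\ref{lem:en},
\[
|t\dot\NN|\lesssim t^\kappa(\NN+t\NN_1)+t^N,\qquad|t^2\dot\NN_1|\lesssim\NN+t^{N+1}.
\]
Integrating from $t=0$, we see that a bound $\NN+t\NN_1\lesssim t^n$ with $n>1$ implies the same bound with $\min(n+\kappa,N)$ in place of $n$. We reach $n=N$ in finitely many steps, and conclude by \eqref{mest}.
\end{proof}

\subsection{An \texorpdfstring{$L^2$}{L2} estimate for the linearized flow}
Let $\mu(\tau)\in[1/2,2]$ and $y_0(\tau)\in\R^d$ be $C^1$ functions on $]-\infty,\tau_0]$ with $\int(|\partial_\tau\mu|+|\partial_\tau y_0|)\,d\tau\le1$. Set
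\[
\Gamma_0h(y)=\mu^{-d/2}h\Big(\frac{y-y_0}\mu\Big),\qquad\widetilde L(\tau)=\mu^{-2}\,\Gamma_0\Big(L+C\!\!\sum_{\chi\in\OO\cup\{Q\}}\!\!(\cdot,\chi)\chi\Big)\Gamma_0^{-1},
\]
with $C$ as in \eqref{coer}. On the interval $[\tau_0-n-1,\tau_0-n]$, denote by $S_n$ the space $L^\infty_\tau L^2\cap L^q_\tau L^q$, and by $S_n'$ the space $L^1_\tau L^2+L^{q'}_\tau L^{q'}$.

\begin{lemma}\label{lem:lin}
Let $h\in C(]-\infty,\tau_0],H^1)$ solve $i\partial_\tau h=\widetilde Lh+\mathcal R$ and tend to $0$ in $L^2$ as $\tau\to-\infty$. Then $\|h\|_{S_n}\lesssim\sum_{n'\ge n}\|\mathcal R\|_{S'_{n'}}$ for all $n\ge0$.
\end{lemma}

\begin{proof}
The operator $\widetilde L$ is symmetric, and it is the sum of $-\Delta$ and an operator which is uniformly bounded on each Sobolev space. By \eqref{coer}, $(\widetilde Lh,h)\approx\|h\|_{H^1}^2$. For a solution of the homogeneous equation, the derivative of $(\widetilde Lh,h)$ is $O\big((|\partial_\tau\mu|+|\partial_\tau y_0|)\|h\|_2^2\big)$. The propagator is therefore uniformly bounded on $H^1$, in both time directions.

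It preserves the form $(ih_1,h_2)$. So it is uniformly bounded on $H^{-1}$ by duality, and on $L^2$ by interpolation. On intervals of length one, the Strichartz estimates hold, because $\widetilde L+\Delta$ is bounded on $L^2$. It remains to split Duhamel's formula into such intervals.
\end{proof}

\subsection{End of the proof}
We compare solutions in the fixed frame \eqref{psi}, with the time $\tau=-1/(\ell^2t)$. Let $\Gamma=\Gamma(t,Z)$ be the unitary operator $\Gamma h=\Gamma_0\big(e^{i\tilde\beta\cdot y+i\tilde b|y|^2/4}h\big)$, where
\[
\mu=\frac{Z^1}\ell,\qquad y_0=\frac{Z^2-v}\ell,\qquad\tilde b=tZ^1(Z^3-Z^1),\qquad\tilde\beta=\frac t2Z^1(Z^4-Z^2).
\]
For a solution as in Lemma~\ref{lem:up}, we have $\psi=e^{i\tilde\gamma}(U+\eta)$, with $U=\Gamma P$, $\eta=\Gamma\eps$ and $\tilde\gamma=\gamma-|a|^2/4t$. By that lemma and \eqref{ode},
\[
\|\eta\|_{H^1}+t\|y\eta\|_2\lesssim t^N,\qquad|\tilde b|+|\tilde\beta|+|\partial_\tau\mu|+|\partial_\tau y_0|\lesssim t^{1+\kappa}.
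\]
With $G$ and $W$ as in \eqref{psieq}, equation \eqref{epseq} becomes
\begin{equation}\label{eta}
i\partial_\tau\eta+\Delta\eta-(\partial_\tau\tilde\gamma)\eta+G\big(f(U+\eta)-f(U)\big)-W\eta=\mu^{-2}\Gamma R,
\end{equation}
where $\mu^2\partial_\tau\tilde\gamma=1+|\tilde\beta|^2+m_3+m_2\cdot\tilde\beta$.

Let $u_1,u_2\in\Sol_T(\ell,v)$ have the same value of $X_+(T)$. For any quantity, we denote by $[\,\cdot\,]$ its value for $u_2$ minus its value for $u_1$, at the same time $t$. Let $\mathsf D=\sup_{]0,T]}|[Z]|$.

\subsubsection*{The modulation terms}
We claim that
\begin{equation}\label{dm}
|[m]|\lesssim t^3\mathsf D+t^2\|[\eta]\|_2.
\end{equation}
At fixed $t$, we view \eqref{sys}, with $\eps=\Gamma^{-1}\eta$, as a linear system for $m$ which depends on $(Z,\eta)$. We let $Z$ and $\eta$ vary along the segments joining their two values.

To differentiate in $Z$, we move $\Gamma$ onto the test functions. For instance, the term $(g(f(P+\eps)-f(P)),i\chi)$ equals $\mu^2(G(f(U+\eta)-f(U)),i\Gamma\chi)$. The $Z$-derivatives of $U$ and of the test functions are $O(\jy^K|\Gamma Q|)$. So, by \eqref{nl} and Lemma~\ref{lem:prof}, the $Z$-derivative of the right hand side of \eqref{sys} is $O(\|\eta\|_{H^1}+t^{N+1})=O(t^3)$.

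By \eqref{nl} again, its derivative with respect to $\eta\in L^2$ is $O(t^2+\|\eta\|_{H^1})=O(t^2)$. The matrix of the system is Lipschitz in $(Z,\eta)$, and $|m|\lesssim t^4$. This proves \eqref{dm}. In the same way,
\[
\|[\mu^{-2}\Gamma R]\|_2\lesssim|[m]|+t^4\mathsf D,\qquad|[\partial_\tau\tilde\gamma]|\lesssim\mathsf D+|[m]|.
\]

\subsubsection*{The remainder}
Define $\Gamma_0$ and $\widetilde L$ from the parameters of $u_1$. Subtracting the equations \eqref{eta}, we get $i\partial_\tau[\eta]=\widetilde L[\eta]+\mathcal R$. The source $\mathcal R$ consists of the following terms.
\begin{itemize}
\item The terms $[\mu^{-2}\Gamma R]$ and $[\partial_\tau\tilde\gamma]\eta_2$, and the variation of $G(f(U+\eta_2)-f(U))$ from $U=U_1$ to $U=U_2$. By the above and \eqref{nl}, their $L^2$ norms are $O(t^3\mathsf D+t^2\|[\eta]\|_2)$.
\item The products of $[\eta]$ with $W$, with $\partial_\tau\tilde\gamma_1-\mu_1^{-2}$, and with $Gf'(U_1)-f'(\Gamma_0Q)$. These three factors are $O(t^{1+\kappa})$ in $L^\infty$.
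\item The product of $[\eta]$ with $G\int_0^1\big(f'(U_1+\eta_1+\vartheta[\eta])-f'(U_1)\big)d\vartheta$. This factor is $O(t^{N\sigma})$ in $L^{(d+2)/2}$, since $f'$ is H\"older continuous of exponent $4/d$ for $d\ge4$, and $|f''(z)|\lesssim|z|^{4/d-1}$ for $d\le3$. The product is $O(t^{1+\kappa}\|[\eta]\|_q)$ in $L^{q'}$.
\item The finite rank part of $\widetilde L[\eta]$. We subtract the relations $(\eta,\Gamma\chi)=0$, $\chi\in\OO$, and $2(\eta,U)+\|\eta\|_2^2=0$ satisfied by the two solutions. This gives $([\eta],\Gamma_0\chi)=O(t^3\mathsf D+t^{1+\kappa}\|[\eta]\|_2)$ for $\chi\in\OO\cup\{Q\}$.
\end{itemize}
Hence $\|\mathcal R\|_{S_n'}\lesssim t_n^3\mathsf D+t_n^{1+\kappa}\|[\eta]\|_{S_n}$, where $t_n=(n+1/T)^{-1}$. By Lemma~\ref{lem:lin},
\[
\sup_{n'\ge n}\|[\eta]\|_{S_{n'}}\lesssim t_n^2\mathsf D+t_n^\kappa\sup_{n'\ge n}\|[\eta]\|_{S_{n'}}.
\]
The supremum is finite because $[\eta]$ is bounded in $H^1$. For small $T$, we conclude that
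\begin{equation}\label{deta}
\|[\eta]\|_2\lesssim t^2\mathsf D,\qquad|[m]|\lesssim t^3\mathsf D.
\end{equation}

\subsubsection*{The parameters}
Let $\partial=t\,d/dt$. We subtract the two systems \eqref{ode}. Using \eqref{deta}, the formulas for $A_2$ and $B_2$, and $HZ^2=O(t^\kappa)$, we find, up to errors $O(t^\kappa\mathsf D)$,
\[
\partial[Z^1]=[Z^3]-[Z^1],\quad\partial[Z^3]=0,\quad\partial[Z^2]=[Z^4]-[Z^2],\quad\partial[Z^4]=d\,\ell^{-2}H[Z^2].
\]
Recall that $[Z]\to0$ as $t\to0$. For the block $(Z^1,Z^3)$, and for the blocks $(Z^2_l,Z^4_l)$ with $h_l\le0$, the linear flow is bounded as $\log t$ increases. These components of $[Z]$ are thus $O(T^\kappa\mathsf D)$.

If $h_l>0$, the function $\varsigma=[Z^4_l]-(\nu_l+1)[Z^2_l]$ satisfies $\partial\varsigma=-(\nu_l+1)\varsigma+O(t^\kappa\mathsf D)$. So $\varsigma=O(t^\kappa\mathsf D)$, and $\partial[Z^2_l]=\nu_l[Z^2_l]+O(t^\kappa\mathsf D)$. Integrating backward from $T$, we get $|[Z_l^2](t)|\le|[Z_l^2](T)|+CT^\kappa\mathsf D$. Finally,
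\[
\frac Xt=Z^2+\frac{Z^1}M\int y|P|^2+\frac\ell M\int y\big(|U+\eta|^2-|U|^2\big),
\]
so $[Z^2]=[X]/t+O(t^2\mathsf D)$. Since $[X_+](T)=0$, we have proved that $\mathsf D\lesssim T^\kappa\mathsf D$.

For small $T$, this forces $\mathsf D=0$. By \eqref{deta}, $[\eta]=0$ and $[m]=0$. Then $[\tilde\gamma]$ is constant, and $u_2=e^{i[\tilde\gamma]}u_1$. \qed

\section{Faster blow-up at degenerate points}\label{sec:fast}

We prove Theorem~\ref{thC}. We use Lemma~\ref{lem:prof} with $j=k$ if $H=0$, and with $j=2$ otherwise. In both cases $k<2j$. The integer $N\ge k$ will be chosen large, and then $T$ small. Let $\omega=t^{k/2}$ and $\kappa=\min(\sigma,1/2)$.

For $0<t_0<T$, let $u$ be the solution whose data at $t_0$ are given by \eqref{mod}, with $w=P(p)$, $\gamma=0$ and
\[
\la=\ell t_0^\theta,\qquad\la_1=\theta\ell t_0^{\theta-1},\qquad a=vt_0,\qquad a_1=v.
\]
If $H\ne0$, the construction of $P$ commutes with the symmetry of $g$, so $u$ is invariant under this symmetry. By uniqueness of the decomposition \eqref{orth}, $a$ and $\beta$ then stay in $\ker H$, and $A_2=B_2=0$ along the solution. In both cases, therefore, $A=A_k+O(|p|^{k+1})$ and $B=B_k+O(|p|^{k+1})$, where $A_k$ and $B_k$ satisfy \eqref{AB}.

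Set $\mathsf x=\la/(\ell t^\theta)$, $\mathsf y=\la_1/(\ell t^{\theta-1})$ and $\mathcal J=\NN+\omega\NN_1$. Assume that on $[t_0,t_1]\subset[t_0,T]$,
\begin{equation}\label{boot2}
|\mathsf x-1|+|\mathsf y-\theta|\le c_2,\qquad|a/t-v|+|a_1-v|\le1,\qquad\mathcal J\le t^\kappa\omega,
\end{equation}
where $c_2$ is a small constant depending only on $k$. Then \eqref{regime} holds, and $|A|+|B|\lesssim t^k=\omega^2$. For small $T$, the constants in these bounds do not depend on $N$. By Lemma~\ref{lem:en},
\[
t\dot{\mathcal J}\le C_1\mathcal J+Ct^{N+1-k/2},\qquad\mathcal J(t_0)=0,
\]
with $C_1$ independent of $N$. We fix $N\ge k$ such that $N+1-k/2>C_1$. Gronwall's lemma gives $\mathcal J\lesssim t^{N+1-k/2}\le t\omega$, and \eqref{mest} gives $|m|\lesssim t^{k+1}$.

By \eqref{ode} and \eqref{AB},
\[
|\dot a_1|\lesssim\la^{-3}(\la t^{k-1}+t^{k+1})\lesssim t^{k/2-2}+t^{(k-2)/4}\lesssim t^{-1/2}.
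\]
Hence $a_1=v+O(t^{1/2})$ and $a=vt+O(t^{3/2})$. It follows that $B=c_1|g_k(v)|t^k(1+O(t^{1/2}))$. By the choice of $\theta$ and $\ell$, the first line of \eqref{ode} becomes
\[
t\dot{\mathsf x}=\mathsf y-\theta\mathsf x+O(t^{1/2}),\qquad t\dot{\mathsf y}=\theta(\theta-1)\mathsf x^{-3}-(\theta-1)\mathsf y+O(t^{1/2}).
\]
The point $(1,\theta)$ is an equilibrium of the unperturbed system. The linearization there has trace $1-2\theta<0$ and determinant $4\theta(\theta-1)>0$. So this equilibrium is exponentially stable as $\log t$ increases. Since we start from it, $|\mathsf x-1|+|\mathsf y-\theta|\lesssim t^c$ for some $c\in\,]0,1/2[$, provided $c_2$ is small.

For small $T$, all the bounds \eqref{boot2} are strictly improved, so they hold on $[t_0,T]$. In particular, for each $t\in[t_0,T]$ there are $\gamma$ and $a$ such that
\[
|a-vt|\lesssim t^{3/2},\qquad\big\|e^{-i\gamma}(\ell t^\theta)^{d/2}u(t,a+\ell t^\theta\,\cdot)-Q\big\|_\Sigma\lesssim t^c,
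\]
uniformly in $t_0$. We let $t_0\to0$ as in \S\ref{sec:ex}. The limit is a solution on $]0,T]$, of mass $M$, with the same property. It is a critical solution with the announced rate. \qed

\end{document}
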